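\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}
\numberwithin{equation}{section}

\newcommand\Aut{\operatorname{Aut}}
\newcommand\Bir{\operatorname{Bir}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Stab{\operatorname{Stab}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Prob{\operatorname{Prob}}
\newcommand\dist{\operatorname{dist}}
\newcommand\PGL{\operatorname{PGL}}
\newcommand\HH{\mathbb H}
\newcommand\PP{\mathbb P}
\newcommand\Z{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\BB{\mathcal B}
\newcommand\CC{\mathcal C}
\newcommand\TT{\mathcal T}
\newcommand\XX{\mathcal X}
\newcommand\YY{\mathcal Y}
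\newcommand\ZZ{\mathcal Z}
\newcommand\om{\omega}
\newcommand\ov{\overline}
\newcommand\dd{\widehat d}

\begin{document}

\title{Boundary amenability of the Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A countable linear group is known to act amenably on some compact space. We
prove the same for countable groups of birational transformations of an
algebraic surface over any field, in particular for subgroups of the plane
Cremona group. In fact these groups have finite decomposition complexity. They
are therefore exact and satisfy the Novikov conjecture.

The Cremona group acts on a hyperbolic space of infinite dimension, to which the
usual bounded geometry arguments do not apply. We replace them with an
equivariant Lipschitz map from the convex hull of an orbit to a simplicial
complex of dimension~9. This map also shows that the action on the limit set,
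with a countable set of cusps removed, is amenable for every quasi-invariant
measure, and it leads to a description of all amenable ergodic actions.
\end{abstract}

\maketitle

\section*{Introduction}

An action of a countable group is \emph{amenable} if there are maps from the
space to probability measures on the group which become equivariant in the
limit \cite{Zimmer84}, \cite{AR00}. This asks much less than amenability of the
group itself: a free group acts amenably on its boundary. A group with a
topologically amenable action on some compact space is called \emph{boundary
amenable}. The property is equivalent to Yu's property~A \cite{HR00} and to
exactness of the reduced $C^*$-algebra \cite{Ozawa00}, and it implies the
Novikov conjecture \cite{Higson00}, \cite{Yu00}.

The basic examples come from hyperbolic spaces. Following work of Adams
\cite{Adams96}, Kaimanovich \cite{Kaimanovich04} proved that a closed group of
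isometries of a proper hyperbolic space acts topologically amenably on the
boundary if either the space is exponentially bounded, or it is CAT($-1$) and
the group has a finite critical exponent. He also showed that some condition of
this kind is necessary. Boundary amenability has since been established for
linear groups \cite{GHW05}, mapping class groups \cite{Kida08},
\cite{Hamenstadt09} and outer automorphism groups of free groups \cite{BGH22}.
It passes from peripheral subgroups to relatively hyperbolic groups
\cite{Ozawa06}, and from vertex stabilizers to groups acting on
finite-dimensional CAT($0$) cube complexes \cite{GN11}. Linear groups have the
stronger property of \emph{finite decomposition complexity} \cite{GTY12},
\cite{GTY13}.

The \emph{plane Cremona group} $\Bir(\PP^2)$ is often studied side by side with
these groups, but none of the above results covers it, and to our knowledge its
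boundary amenability has been open over every field. It has finitely generated
subgroups which are not linear \cite{Cornulier17}. It acts on a hyperbolic space
\cite{Manin86}, \cite{Cantat11} and on a CAT($0$) cube complex \cite{LU21}, but
both are infinite-dimensional, and even a proper action on such a space does not
make a group exact \cite{Osajda20}.

\medskip

We prove that \emph{every countable group of birational transformations of an
algebraic surface, over an arbitrary field, has finite decomposition complexity,
and hence is boundary amenable}. The same follows for complex threefolds which
are not rationally connected. We also prove amenability of the natural boundary
action of the Cremona group, and show that its amenable actions are
``elementary'', in a sense close to that of \cite{Kaimanovich04}. The Cremona
groups of dimension three and higher remain beyond our method.

In the CAT($-1$) case, Kaimanovich uses the growth condition only to construct
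an \emph{equivariant Lipschitz family of probability measures}, which he then
averages along geodesic rays. Our main observation is that the Cremona group has
such a family for an arithmetic reason. Its hyperbolic space contains an
integral lattice, on which a Weyl group of infinite rank acts. Ten orbits of
lattice vectors have the property that, seen from any point of the convex hull
of the Cremona orbit, at least one of them has a \emph{unique nearest vector,
with a uniform gap} to the second nearest. The gaps are the weights of our
measures, and the stabilizers of the vectors are built from linear groups.

\medskip

The paper is organized as follows. Section~\ref{sec:geometry} concerns the
hyperbolic space. We prove the existence of the gap (Theorem~\ref{th:gap}) and
draw two consequences: the convex hull has finite asymptotic dimension once its
cusps are collapsed (Theorem~\ref{th:asdim}), and there are approximately
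invariant boundary maps (Theorem~\ref{th:lambda}).

Section~\ref{sec:stabilizers} deals with the parts of the group which this
geometry does not see. We first treat stabilizers of lattice vectors
(Proposition~\ref{pr:stab}), then sets of transformations of bounded degree with
respect to such a vector (Proposition~\ref{pr:degree}), and finally balls in the
collapsed space (Proposition~\ref{pr:balls}).

In Section~\ref{sec:amenability} these results are combined to give the main
theorem (Theorem~\ref{th:main}), amenability of the boundary action
(Theorem~\ref{th:boundary}) and the description of amenable actions
(Theorem~\ref{th:elementary}). We end with examples which limit possible
improvements.

\section{Asymptotic geometry of the Picard--Manin space}\label{sec:geometry}

Until Section~\ref{sec:amenability} we fix a \emph{countable} algebraically
closed field $k$, so that $G=\Bir(\PP^2_k)$ is a countable group.

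\subsection{The hyperbolic space}

We recall the construction from \cite{Manin86}, \cite{Cantat11}. Let $\ZZ$ be
the inductive limit of the groups $\Pic(S)$, where $S$ runs over the iterated
blow-ups of $\PP^2$. Let $\BB$ be the countable set of points of $\PP^2$,
infinitely near points included. The class $\ell$ of a line and the exceptional
classes $e_p$, $p\in\BB$, form an orthogonal basis of $\ZZ$ for the intersection
form, with $\ell^2=1$ and $e_p^2=-1$. A class
$$
x=d\,\ell-\sum_p m_pe_p
$$
has \emph{degree} $d=x\cdot\ell$ and \emph{multiplicities} $m_p=x\cdot e_p$. We
put $\kappa(x)=3d-\sum m_p$, so that $\kappa(x)=-K_S\cdot x$ for $x\in\Pic(S)$.
Any smooth projective surface $S$ with a birational map to $\PP^2$ gives the
same limit, now written as the sum of $\Pic(S)$ and of the exceptional classes
over $S$. In particular, $G$ acts on $\ZZ$ and preserves the intersection form.

The action extends to the Hilbert space of real classes with $\sum
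m_p^2<\infty$. The \emph{positive cone} consists of the classes $y$ with
$y^2\ge0$ and $y\cdot\ell>0$. The product of two such classes is positive unless
they are isotropic and proportional. The set $\HH$ of classes in the positive
cone with $z^2=1$, equipped with the metric $\cosh d(z,z')=z\cdot z'$, is the
infinite-dimensional real hyperbolic space. Its boundary points are the
isotropic rays of the positive cone.

If $\gamma$ is a unit speed geodesic and $y$ lies in the positive cone, then
\begin{equation}\label{eq:exp}
\gamma(t)\cdot y=ae^t+be^{-t}\qquad\text{with } a,b\ge0\;.
\end{equation}
Hence the function $z\mapsto\log(z\cdot y)$ is $1$-Lipschitz on $\HH$, and its
sublevel sets are convex. We shall use convergence of geodesics in the following
form.

\begin{lem}\label{lem:thin}
Let $\gamma,\gamma'$ be the geodesics from $o\in\HH$ to $x,x'\in\HH$, and let
$u=\frac12[d(o,x)+d(o,x')-d(x,x')]$. Then
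$$
d(\gamma(s),\gamma'(s))\le e^{s-u}\qquad\text{for } 0\le s\le u\;.
$$
\end{lem}

\begin{proof}
Put $a=d(o,x)$ and $a'=d(o,x')$, and let $\theta$ be the angle at $o$. By the law
of cosines,
$$
\sin^2\frac\theta2=\frac{\sinh(a-u)\sinh(a'-u)}{\sinh a\,\sinh a'}\le e^{-2u}\;.
$$
The distance $D=d(\gamma(s),\gamma'(s))$ satisfies $D\le2\sinh(D/2)=2\sinh
s\,\sin(\theta/2)$.
\end{proof}

\subsection{The Weyl group}

A class $\alpha$ with $\alpha^2=-2$ defines the reflection $v\mapsto
v+(v\cdot\alpha)\alpha$. Let $W$ be the group generated by the reflections in
the classes $e_p-e_q$ and $\ell-e_p-e_q-e_r$, for distinct $p,q,r\in\BB$. It
preserves $\kappa$ and the positive cone, contains all finitely supported
permutations of the $e_p$, and is normalized by the group $\Sym(\BB)$ of all
their permutations. The following fact is well known, see \cite{BC16}.

\begin{prop}\label{pr:weyl}
Every $g\in G$ acts on $\ZZ$ as a product $w\pi$ with $w\in W$ and
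$\pi\in\Sym(\BB)$.
\end{prop}

\begin{proof}
By the Noether--Castelnuovo theorem, $G$ is generated by $\PGL_3(k)$ and the
standard quadratic involution. The former acts by permutations. The latter is an
automorphism of the blow-up $S$ of three points $p,q,r$. It acts on $\Pic(S)$ as
the reflection in $\ell-e_p-e_q-e_r$ and permutes the remaining exceptional
classes.
\end{proof}

In particular, every $W$-orbit in $\ZZ$ is $G$-invariant.

Choose distinct points $p_1,\dots,p_N\in\BB$ with $N\ge10$, and write
$e_i=e_{p_i}$. The reflections $s_0,\dots,s_{N-1}$ in the classes
$$
\alpha_0=\ell-e_1-e_2-e_3\;,\qquad\alpha_j=e_j-e_{j+1}\quad(1\le j<N)
$$
generate a Coxeter group $W_N$ of type $E_N$. Any given element of $W$ belongs to
$W_N$ once the list of points is suitably extended. Put
$$
\om_0=\ell\;,\quad\om_1=\ell-e_1\;,\quad\om_2=2\ell-e_1-e_2\;,\quad
\om_i=3\ell-e_1-\dots-e_i\quad(3\le i\le N)\;.
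$$
Then $\om_i\cdot\alpha_j=\delta_{ij}$. A real combination $v$ of
$\ell,e_1,\dots,e_N$ is \emph{dominant} if $v\cdot\alpha_j\ge0$ for all $j$.

\begin{lem}\label{lem:dominant}
Let $v$ be dominant and $w\in W_N$. Then $wv-v=\sum n_j\alpha_j$ with all
$n_j\ge0$, and the stabilizer of $v$ in $W_N$ is generated by those $s_j$ which
fix $v$. If $v=\om_i$ and $wv\ne v$, then $n_i\ge1$.
\end{lem}

\begin{proof}
The first two claims are standard \cite[Proposition~3.12]{Kac90}. More precisely,
if the letters of a reduced word for $w$ are applied to $v$ one at a time, then
each letter $s_j$ adds a non-negative multiple of $\alpha_j$. The first letter to
move $\om_i$ is $s_i$, and it adds $\alpha_i$.
\end{proof}

Let $\CC$ be the set of finite non-negative combinations of elements of $W\ell$,
and put $\XX=\CC\cap\HH$. This is a convex subset of $\HH$ which is invariant
under $W$ and $G$ and contains $G\ell$. We have
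\begin{equation}\label{eq:cone}
\kappa(z)\ge0\quad\text{and}\quad z\cdot e_p\ge0\qquad\text{for all }
z\in\CC,\ p\in\BB\;.
\end{equation}
Indeed, $\kappa=3$ on $W\ell$. For the second inequality, number the points so
that $p=p_N$. The class $e_N$ is dominant, so Lemma~\ref{lem:dominant} gives
$w\ell\cdot e_N=\ell\cdot w^{-1}e_N\ge0$.

\subsection{A substitute for bounded geometry}

Put
$$
\YY_i=W\om_i\quad(0\le i\le9)\;,\qquad\YY=\YY_0\cup\dots\cup\YY_9\;.
$$
These sets do not depend on the choice of the points $p_j$. They are
$G$-invariant and consist of primitive vectors of $\ZZ$ in the positive cone.
They are pairwise disjoint, as the following table shows.
$$
\begin{array}{c|cccccccccc}
i&0&1&2&3&4&5&6&7&8&9\\ \hline
y^2&1&0&2&6&5&4&3&2&1&0\\
\kappa(y)&3&2&4&6&5&4&3&2&1&0
\end{array}
$$
Geometrically, $\om_1$ is the class of a pencil of lines, $\om_9$ is the class of
cubics through nine points, and the other eight classes are polarizations of del
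Pezzo surfaces. An element of $\YY$ need not be nef, and we never use nefness of
these classes.

\begin{defn}
The \emph{gap function} of a class $y\in\YY_i$ is
$$
\psi_y(z)=\max\left\{0,\ \min\left\{\log\frac{230}{z\cdot y},\
\inf_{y'\in\YY_i\setminus\{y\}}\log\frac{z\cdot y'}{z\cdot y}\right\}\right\},
\qquad z\in\HH\;.
$$
\end{defn}

The functions $\psi_y$ are $2$-Lipschitz, and $\psi_{gy}(gz)=\psi_y(z)$ for $g$
in $W$ or $G$. If $\psi_y(z)>0$, then $z$ belongs to
$$
U_y=\{z\in\HH:z\cdot y\le230\}\;,
$$
and $y$ is the unique element of $\YY_i$ which minimizes the product with $z$.
Thus \emph{at most ten gap functions are positive at any point}.

\begin{thm}\label{th:gap}
For every $z\in\XX$ there is $y\in\YY$ with $\psi_y(z)\ge1/346$.
\end{thm}

\begin{proof}
Choose $p_1,\dots,p_N$ so that $z$ is a combination of $\ell,e_1,\dots,e_N$.
Since $z^2>0$, the products of $z$ with the lattice vectors $w\ell$, $w\in W_N$,
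attain a minimum. The claim is $W$-invariant, so we may assume that $z$ has the
smallest degree $d$ in its $W_N$-orbit and that $m_1\ge\dots\ge m_N$. Then $z$ is
dominant, and $m_N\ge0$ by \eqref{eq:cone}. Consequently
$$
z=\sum_{j=0}^Nc_j\om_j\;,\qquad c_j=z\cdot\alpha_j\ge0\quad(j<N)\;,\qquad
c_N=m_N\ge0\;.
$$
Let $c_i$ be the largest of $c_0,\dots,c_9$. Since $\kappa(z)\ge0$ and
$\kappa(\om_j)=9-j$ for $j\ge3$,
$$
\sum_{j\ge10}c_j\le\sum_{j\ge10}(j-9)c_j\le\sum_{j\le9}\kappa(\om_j)c_j\le30c_i\;.
$$
Therefore
$$
1\le d=c_0+c_1+2c_2+3\sum_{j\ge3}c_j\le115c_i\;.
$$

Put $h_j=z\cdot\om_j$. For $j\le9$ we have $0<h_j\le3d$, and for $j\ge10$ we have
$h_j\ge\kappa(z)\ge0$. Thus all terms in $1=z^2=\sum c_jh_j$ are non-negative,
and $h_i\le1/c_i\le115$.

Now let $y\in\YY_i$ be different from $\om_i$. After appending further points to
our list, we have $y=w\om_i$ with $w\in W_N$. The class $z$ stays dominant,
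because the new multiplicities are zero. By Lemma~\ref{lem:dominant},
$$
\frac{z\cdot y}{z\cdot\om_i}\ge1+\frac{c_i}{h_i}\ge1+\frac1{345}\;.
$$
Hence $\psi_{\om_i}(z)\ge\min\{\log2,\log(346/345)\}\ge1/346$.
\end{proof}

The map $z\mapsto(\psi_y(z))_y$ from $\HH$ to $\ell^1(\YY)$ is $40$-Lipschitz. By
Theorem~\ref{th:gap} its norm is at least $1/346$ on the closure $\ov\XX$ of
$\XX$ in $\HH$. Normalizing it, we obtain

\begin{cor}\label{cor:Phi}
There is a $G$-equivariant Lipschitz map $\Phi:\ov\XX\to\Prob(\YY)$ such that
$\Phi(z)$ has at most ten atoms, and $z\in U_y$ for each of its atoms $y$.
\end{cor}

\begin{rem}
Reduction to a dominant class is Noether's classical method of lowering the
degree by quadratic transformations, and the numbers $c_j$ are the usual
coordinates in a Weyl chamber. The Voronoi tessellation of the single orbit
$G\ell$ was studied by Lonjou \cite{Lonjou19a}. What we add is that ten
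tessellations together give a cover with a uniform Lebesgue number.
\end{rem}

\subsection{Collapsing the cusps}

We call the isotropic classes $y\in\YY_1\cup\YY_9$, and the corresponding
boundary points, \emph{cusps}. Put $B_y=\{z\in\HH:z\cdot y\le1/2\}$. For distinct
cusps $y,y'$ and any $z\in\HH$,
$$
1\le y\cdot y'\le2(z\cdot y)(z\cdot y')\;.
$$
The first inequality holds by integrality, and the second is the Cauchy--Schwarz
inequality in $z^\perp$. So $z\cdot y'\ge1$ on $B_y$. It follows that the
horoballs $B_y$ are at distance at least $\log2$ from each other, and that
$\psi_y\ge\log2$ on $B_y$.

Let $h(z)$ be the infimum of $z\cdot y$ over all cusps $y$, and put
$$
\rho(z)=\min\bigl\{1,\max\{0,\log(4h(z))\}\bigr\}\;.
$$
This function is $G$-invariant and $1$-Lipschitz. It vanishes on the horoballs
$\{z\cdot y\le1/4\}$ and is at least $\log2$ outside the union of the $B_y$. The
\emph{thick length} of a geodesic segment is the integral of $\rho$ over it, and
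$L(z,z')$ denotes the thick length of $[z,z']$. We shall use the following
consequence of the above bounds.

\begin{lem}\label{lem:count}
A geodesic segment or ray of thick length at most $r$ meets at most $1+3r$
horoballs $B_y$, and its part outside the horoballs has length at most $2r$.
\end{lem}

The inscribed circle of a geodesic triangle cuts each side into two segments. By
Lemma~\ref{lem:thin}, the thick lengths of the two segments adjacent to the same
vertex differ by at most $1$. Hence $L(z,z'')\le L(z,z')+L(z',z'')+2$, and
$$
\dd(z,z')=L(z,z')+2\qquad(z\ne z')
$$
defines a $G$-invariant metric on $\HH$ with $\dd\le d+2$.

The sets $U_y$, $y\in\YY$, have uniformly bounded $\dd$-diameter. Indeed, if
$y^2>0$, then $U_y$ is a ball of bounded radius. If $y$ is a cusp, then $U_y$ lies
within distance $\log920$ of the convex set $\{z\cdot y\le1/4\}$, on which $\rho$
vanishes.

Recall that a metric space has \emph{asymptotic dimension} at most $n$ if for
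every $r$ it has a partition into uniformly bounded parts such that any set of
diameter at most $r$ meets at most $n+1$ parts.

\begin{thm}\label{th:asdim}
The space $(\XX,\dd)$ has asymptotic dimension at most $19$.
\end{thm}

\begin{proof}
Given $r>0$, put $\delta=1/4000$ and $\Delta=2r+2\log(1/\delta)$. For $x\in\XX$
let $\gamma_x$ be the geodesic from $\ell$ to $x$, let $L_x(t)$ be the thick length
of $\gamma_x[0,t]$, and let $j(x)$ be the integer part of $L(\ell,x)/\Delta$. If
$j(x)\ge1$, let $t(x)$ be the first time at which
$L_x(t)=(j(x)-\frac12)\Delta$, and put $z(x)=\gamma_x(t(x))\in\XX$. Choose a
class $y(x)\in\YY$ with
$$
\psi_{y(x)}(z(x))\ge1/346\;,
$$
taking $y(x)=y$ whenever $z(x)\in B_y$. One part of our partition is the set
$\{j=0\}$. The others are the level sets of the pair $(j(x),y(x))$. They are
uniformly bounded, because $z(x)\in U_{y(x)}$ and $L(z(x),x)\le3\Delta/2$.

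We claim that if $\dd(x,x')\le r$ and $j(x)=j(x')=j\ge1$, then
\begin{equation}\label{eq:claim}
\psi_{y(x')}(z(x))>0\;.
\end{equation}
The theorem follows from this claim. On a set of diameter at most $r$ the index
$j$ takes at most two values, and for each of them \eqref{eq:claim} leaves at most
ten possible classes.

To prove the claim, assume that $x\ne x'$, and let $u$ be as in
Lemma~\ref{lem:thin}, with $o=\ell$. Comparing the two segments of the triangle
$\ell,x,x'$ adjacent to $x$, we get
$$
L_x(u)\ge L(\ell,x)-L(x,x')-1\ge j\Delta-r\;.
$$
Since $\rho\le1$, it follows that $u-t(x)\ge\Delta/2-r=\log(1/\delta)$, and the
same holds for $x'$. We shall show that either $d(z(x),z(x'))\le5\delta$, or both
points lie in one horoball $B_y$. Each alternative implies \eqref{eq:claim}, the
first one because $10\delta<1/346$.

This dichotomy is symmetric in $x$ and $x'$, so assume that $t=t(x)\le t(x')=t'$.
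By Lemma~\ref{lem:thin},
$$
d(z(x),\gamma_{x'}(t))\le\delta\;,\qquad|L_x(t)-L_{x'}(t)|\le\delta\;.
$$
As $L_{x'}(t')=L_x(t)$, the segment $\sigma=\gamma_{x'}[t,t']$ has thick length
at most $\delta$. If $\rho\ge1/2$ at some point of $\sigma$, then $\rho\ge1/4$
within distance $1/4$ of that point. This forces $\sigma$ to have length at most
$4\delta$, which gives the first alternative. Otherwise $h<e^{1/2}/4$ on $\sigma$.
Being connected, $\sigma$ then lies in a single horoball $\{z\cdot
y<e^{1/2}/4\}$. Since $e^{1/2+\delta}/4<1/2$, both $z(x)$ and $z(x')$ belong to
$B_y$.
\end{proof}

\begin{rem}
The metric $\dd$ is a version of Farb's electric metric \cite{Farb98}. Covers by
shadows were used in the same way for hyperbolic groups \cite{Roe05}, relatively
hyperbolic groups \cite{Osin05} and curve graphs \cite{BF08}. In those cases their
multiplicity is bounded by a local finiteness property, whose role is played here
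by Theorem~\ref{th:gap}. Lonjou \cite{Lonjou19b} constructed a hyperbolic graph
for the Cremona group as an analogue of the curve graph.
\end{rem}

\subsection{Boundary maps}

Let $\Lambda$ be the set of isotropic rays in the closure of the cone $\CC$. It
contains the limit set of $G$. A geodesic ray from a point of $\XX$ to a point of
$\Lambda$ stays in $\ov\XX$. Denote by $\Lambda_0$ the complement of the cusps in
$\Lambda$.

\begin{thm}\label{th:lambda}
There are a constant $C$ and $G$-equivariant Borel maps
$\lambda_T:\XX\times\Lambda_0\to\Prob(\YY)$, $T>0$, such that
$$
\|\lambda_T(z,\xi)-\lambda_T(z',\xi)\|\le\frac{C(1+d(z,z'))}T\;,\qquad
\lambda_T(z,\xi)(\{y\})\le\frac CT
$$
for all $z,z'\in\XX$, $\xi\in\Lambda_0$ and $y\in\YY$.
\end{thm}

\begin{proof}
The ray $\gamma$ from $z$ to $\xi$ has infinite thick length. Otherwise it would
eventually stay in one horoball $B_y$ by Lemma~\ref{lem:count}, and $\xi$ would be
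the cusp $y$ by \eqref{eq:exp}. Let $t_T$ be the first time at which the thick
length reaches $T$, and put
$$
\lambda_T(z,\xi)=\frac1T\int_0^{t_T}\rho(\gamma(t))\,\Phi(\gamma(t))\,dt\;.
$$
The class $y$ receives mass only while $\gamma$ is in the convex set $U_y$. This
set has uniformly bounded $\dd$-diameter, which gives the second inequality.

Let $\gamma'$ be the ray from $z'$ to $\xi$, and put $D=d(z,z')$. Apply
Lemma~\ref{lem:thin} at a vertex tending to $\xi$. It shows that, after removing
initial segments of total length $D$, the two rays are at distance at most
$e^{-t}$ at time $t$. We may assume that $T>D$. The map $\rho\Phi$ is Lipschitz,
so its integrals over the remaining parts of the rays, up to the earlier of the
two stopping times, differ in norm by at most a constant $C'$. The initial
segments contribute mass at most $D$. Both integrals have total mass $T$, so the
unmatched final segment contributes at most $D+C'$. Hence the two measures differ
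by at most $2(D+C')/T$.
\end{proof}

\begin{rem}
This is the averaging procedure of \cite{Kaimanovich04} for CAT($-1$) spaces, with
$\Phi$ in place of the pre-Patterson measures and thick length in place of length.
\end{rem}

\section{Stabilizers and their neighbourhoods}\label{sec:stabilizers}

\subsection{Decomposition complexity}

A family $\cA$ of metric spaces is \emph{$r$-decomposable} over a family $\cA'$ if
every $A\in\cA$ can be written as $A_0\cup A_1$, where each $A_i$ is a union of
members of $\cA'$ at mutual distances greater than $r$. Consider the smallest
class of families which contains the uniformly bounded ones, and contains every
family that is, for each $r$, $r$-decomposable over a family in the class. Its
members are said to have \emph{finite decomposition complexity} (FDC)
\cite{GTY12}. We say that a group has FDC if each of its countable subgroups does,
with respect to some (equivalently, any) proper left-invariant metric.

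We need the following properties, see \cite[Sections 3--5]{GTY13}.
\begin{itemize}
\item[(D1)] Spaces of finite asymptotic dimension have FDC (for spaces which are
not proper, see also \cite{Kasprowski22}).
\item[(D2)] Let $Y$ be a space with FDC, and let $f_A:A\to Y$, $A\in\cA$, be
\emph{uniformly expansive}: the distance between two images is bounded in terms of
the distance between the points, independently of $A$. Suppose that for every $R$
the family of all preimages of sets of diameter at most $R$ has FDC. Then $\cA$
has FDC.
\item[(D3)] Finitely many spaces with FDC form a family with FDC. If $\cA$ has FDC
and $n$ is fixed, then so does any family of spaces each of which is a union of
$n$ subspaces isometric to subspaces of members of $\cA$.
\item[(D4)] Finite groups, abelian groups and linear groups over any field have
FDC. The property passes to subgroups and extensions.
\item[(D5)] A countable group with FDC has property A.
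\end{itemize}

The next lemma will be applied twice. For a set $I$ and an integer $b$, let
$V_b(I)$ be the space of functions $I\to[0,\infty)$ with at most $b$ non-zero
values, equipped with the supremum metric.

\begin{lem}\label{lem:sparse}
Let $A\to V_b(I)$, $x\mapsto v_x$, $A\in\cA$, be uniformly expansive maps. For
$F\subset I$ with $|F|\le b$ put
$$
A(F,R)=\{x\in A:\ v_x>0\text{ on }F,\ v_x\le R\text{ on }I\setminus F\}\;.
$$
If for every $R$ the family of all the sets $A(F,R)$ has FDC, then $\cA$ has FDC.
\end{lem}

\begin{proof}
For $v\in V_b(I)$ and $1\le|F|\le b$ put
$$
u_F(v)=\max\Bigl\{0,\ \min_Fv-\sup_{I\setminus F}v\Bigr\}\;.
$$
These functions are $2$-Lipschitz, and $v=\sum_Fu_F(v)\mathbf 1_F$. For each $j$
at most one $F$ with $|F|=j$ has $u_F(v)>0$. So the $u_F$ with $|F|=j$ define a
Lipschitz map to a wedge of half-lines. Together these maps give a bi-Lipschitz
embedding of $V_b(I)$ into a product of $b$ trees, and $V_b(I)$ has FDC by (D1).

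If a subset of $V_b(I)$ has diameter at most $R$ and contains $v$, then its
preimage in $A$ lies in $A(F,2R)$ for $F=\{v>R\}$. Now apply (D2).
\end{proof}

\subsection{Stabilizers of classes}

\begin{lem}\label{lem:fields}
Let $K/E$ be a finitely generated field extension. A subgroup of finite index in
$\Aut(K/E)$ embeds in the group of birational transformations of a variety over
$\ov E$ whose dimension is the transcendence degree of $K/E$. If this degree is at
most $1$, then $\Aut(K/E)$ has FDC.
\end{lem}

\begin{proof}
The algebraic closure $E'$ of $E$ in $K$ is finite over $E$, so $\Aut(K/E')$ has
finite index. The ring $K\otimes_{E'}\ov E$ has a unique prime ideal. The quotient
by this ideal is a function field over $\ov E$ which contains $K$, and
$\Aut(K/E')$ acts on it faithfully. The automorphism group of a smooth projective
curve over $\ov E$ is $\PGL_2(\ov E)$ or is virtually abelian, so the last claim
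follows from (D4).
\end{proof}

Stabilizers below are taken in $G$. Let $y\in\ZZ$ have positive degree, and choose
a blow-up $S$ of $\PP^2$ with $y\in\Pic(S)$. For $n\ge1$ the class $K_S-ny$ has
negative degree and so has no sections. The Riemann--Roch theorem gives
\begin{equation}\label{eq:RR}
h^0(S,ny)\ge1+\tfrac12\bigl(n^2y^2+n\kappa(y)\bigr)\;.
\end{equation}
Choose a divisor in the class $ny$ and regard $V=H^0(S,ny)$ as a space of rational
functions. This space does not change under further blow-ups. If $gy=y$, then the
divisor and its image under $g$ are linearly equivalent on a common resolution, so
$g$ maps $V$ to $fV$ for some rational function $f$. Thus $\Stab(y)$ acts on $V$
projectively, and the kernel of this action fixes the ratios of elements of $V$.

\begin{lem}\label{lem:nine}
For $y\in\YY_9$ there is a $\Stab(y)$-invariant sublattice $M_y\subset\ZZ$ of rank
$10$ which contains an element of $\YY_0$. The image of $\Stab(y)$ in the
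automorphism group of $M_y$ is virtually abelian.
\end{lem}

\begin{proof}
By Proposition~\ref{pr:weyl} it is enough to consider the stabilizer of $\om_9$ in
the group $W\Sym(\BB)$ and the lattice $M=\langle\ell,e_1,\dots,e_9\rangle$. Let
$w\pi$ fix $\om_9$. Since $W$ contains the finitely supported permutations, we may
assume that $\pi$ fixes $p_1,\dots,p_9$. Then $w$ fixes $\om_9$, and by
Lemma~\ref{lem:dominant} it is a product of reflections $s_j$ with $j\ne9$. Those
with $j\ge10$ are trivial on $M$. Those with $j\le8$ preserve $M$ and generate the
affine Weyl group of type $E_8$, which is virtually abelian.
\end{proof}

\begin{prop}\label{pr:stab}
Let $y\in\ZZ$ have positive degree. If $y^2>0$ or $y\in\YY$, then $\Stab(y)$ has
FDC.
\end{prop}

\begin{proof}
If $y^2>0$ or $y\in\YY_1$, then $h^0(S,ny)\ge2$ for some $n$ by \eqref{eq:RR}. The
ratios of sections then generate a subfield $E\subset k(\PP^2)$ of positive
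transcendence degree over $k$. So $\Stab(y)$ is an extension of a linear group by
a subgroup of $\Aut(k(\PP^2)/E)$, and we apply Lemma~\ref{lem:fields} and (D4).

If $y\in\YY_9$, then by Lemma~\ref{lem:nine} the group $\Stab(y)$ is an extension
of a virtually abelian group by a group fixing a class of square $1$. The latter
has FDC by the first case.
\end{proof}

The next statement is needed only for the boundary action.

\begin{prop}\label{pr:solvable}
Let $H\subset G$ be a subgroup fixing three linearly independent classes in $\ZZ$
whose span contains a class of positive square. Then $H$ is virtually solvable. In
particular, $\Stab(y)$ is amenable for every $y\in\YY_9$.
\end{prop}

\begin{proof}
The group $H$ fixes some $y\in\ZZ$ with $y^2>0$ and $y\cdot\ell>0$. By
\eqref{eq:RR} this class is big. So for some $n$ the system $|ny|$ maps $\PP^2$
birationally onto a surface on which $H$ acts by projective transformations. The
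action lifts to the minimal resolution $S_1$ of the normalization of this surface.
The points over $S_1$ at which one of the three classes has non-zero multiplicity
form a finite $H$-invariant set. Blow them up, together with all points below
them. We get a surface $S$ such that $H\subset\Aut(S)$ and $\Pic(S)$ contains the
three classes.

Since $H$ fixes a class of positive square, a subgroup $H'$ of finite index acts
trivially on $\Pic(S)$. As $\Pic(S)$ has rank at least $3$, there is a birational
morphism from $S$ to a Hirzebruch surface $\mathbb F_a$ which is not an
isomorphism. The group $H'$ preserves every curve of negative self-intersection.
It therefore descends to $\mathbb F_a$, fixes a point $q$ there, and preserves
each ruling. Its image in the automorphism group of the base $\PP^1$ fixes a point
and is solvable. The kernel acts faithfully on the generic fibre and fixes a
rational point of it. This point is given by the negative section if $a>0$, and by
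the line of the other ruling through $q$ if $a=0$. So the kernel is solvable as
well.

The last claim follows by applying this to the kernel of the action of $\Stab(y)$
on $M_y$.
\end{proof}

\subsection{Sets of bounded degree}

Fix a proper left-invariant metric on $G$, and write $|g|=\dist(1,g)$. For
$y\in\YY$ and an integer $D\ge1$ put
$$
A_{y,D}=\{g\in G:g\ell\cdot y\le D\}\;.
$$

\begin{prop}\label{pr:degree}
For every $D$ the family $\{A_{y,D}\}_{y\in\YY}$ has FDC.
\end{prop}

\begin{proof}
Say that $e\in\ZZ$ \emph{is a point at} $g\in G$ if $g^{-1}e=e_p$ for some
$p\in\BB$. No class is a point at every $g$. Indeed, an infinitely near point
becomes a proper point after finitely many quadratic transformations, each based
at the proper point below it and at two general points. One more quadratic
transformation, based at the point itself, turns its class into a class of degree
$1$. So we can define
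$$
\tau_e(g)=\dist\bigl(g,\{g'\in G:e\text{ is not a point at }g'\}\bigr)\;.
$$
This function is $1$-Lipschitz, and it is positive exactly when $e$ is a point at
$g$.

By Proposition~\ref{pr:weyl}, for each $s\in G$ all but finitely many $e_p$ are
points at $s$. Let $P_R$ be the finite set of those $p$ for which $e_p$ fails to be
a point at some $s$ with $|s|\le R$. By left invariance of the metric,
\begin{equation}\label{eq:PR}
\tau_{ge_p}(g)\le R\quad\Longrightarrow\quad p\in P_R\;.
\end{equation}

For $g\in A_{y,D}$ and $e\in\ZZ$ put $v_g(e)=\tau_e(g)$ if $y\cdot e\ne0$, and
$v_g(e)=0$ otherwise. Write
$$
g^{-1}y=d\,\ell-\sum m_pe_p\;.
$$
Then $1\le d\le D$, and $\sum m_p^2\le D^2$ because $y^2\ge0$. The support of $v_g$
consists of the classes $ge_p$ with $m_p\ne0$. We thus have $1$-Lipschitz maps
$A_{y,D}\to V_{D^2}(\ZZ)$, and by Lemma~\ref{lem:sparse} it remains to consider the
sets $A_{y,D}(F,R)$ for fixed $R$.

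Put
$$
y_F=y+\sum_{e\in F}(y\cdot e)\,e\;.
$$
If $g\in A_{y,D}(F,R)$, then every $e\in F$ is a point at $g$, and $g^{-1}y_F$ is
obtained from $g^{-1}y$ by erasing the corresponding non-zero multiplicities. In
particular, $g^{-1}y_F$ has positive square if $F\ne\varnothing$, and lies in $\YY$
if $F=\varnothing$. By \eqref{eq:PR} its remaining multiplicities are supported in
$P_R$. Hence $g^{-1}y_F$ belongs to a finite set $\Sigma$ of classes to which
Proposition~\ref{pr:stab} applies, and $\Sigma$ depends only on $D$ and $R$.
Therefore
$$
A_{y,D}(F,R)\subset\bigcup_{x\in\Sigma}\{g\in G:gx=y_F\}\;.
$$
Each set on the right is empty or a left coset of $\Stab(x)$, hence isometric to
$\Stab(x)$. The claim follows from Proposition~\ref{pr:stab} and (D3).
\end{proof}

\begin{rem}
The exceptional classes used here correspond to hyperplanes of the cube complex of
Lonjou and Urech \cite{LU21}. A bound on the degree leaves only boundedly many
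relevant hyperplanes at each $g$. This is why the infinite dimension of that
complex causes no difficulty, cf.\ \cite{GN11}.
\end{rem}

\subsection{Balls in the collapsed space}

\begin{prop}\label{pr:balls}
For every $r$ the set $Q=\{g\in G:L(\ell,g\ell)\le r\}$ has FDC.
\end{prop}

\begin{proof}
For $g\in Q$ and a cusp $y$, let
$$
v_g(y)=\max\Bigl\{0,\ \max_{z\in[\ell,g\ell]}\bigl(-\log(2\,z\cdot y)\bigr)\Bigr\}
$$
be the depth to which the segment $[\ell,g\ell]$ enters $B_y$. By
Lemma~\ref{lem:count}, at most $b=\lfloor1+3r\rfloor$ of these numbers are
non-zero. The Hausdorff distance between $[\ell,g\ell]$ and $[\ell,g'\ell]$ is at
most $d(g\ell,g'\ell)$, which is bounded in terms of $|g^{-1}g'|$. So $g\mapsto
v_g$ is uniformly expansive, and Lemma~\ref{lem:sparse} applies.

Let $g\in Q(F,R)$. For a cusp $y\notin F$, the function $z\cdot y$ takes values in
$[e^{-R}/2,1/2]$ on $[\ell,g\ell]\cap B_y$. By \eqref{eq:exp} the length $l$ of
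this intersection satisfies $\cosh(l/2)\le e^R$, so $l\le2R+2$. Consider the part
of $[\ell,g\ell]$ after its last point in $\bigcup_{y\in F}B_y$, or the whole
segment if $F$ is empty. By Lemma~\ref{lem:count} its length is at most
$$
D_0=2r+b(2R+2)\;.
$$
Hence $g\ell\cdot y\le e^{D_0}$ for some $y\in F\cup\{\ell\}$. Thus $Q(F,R)$ is
covered by at most $b+1$ sets $A_{y,D}$, with $D$ depending only on $r$ and $R$.
The claim follows from Proposition~\ref{pr:degree} and (D3).
\end{proof}

\section{Amenability}\label{sec:amenability}

\subsection{Groups}

\begin{thm}\label{th:main}
Let $E$ be any field, and let $K/E$ be a finitely generated extension of
transcendence degree at most $2$. Then every countable subgroup of $\Aut(K/E)$ has
finite decomposition complexity. In particular, this holds for countable groups of
birational transformations of an algebraic surface, and for countable subgroups of
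the plane Cremona group over any field.
\end{thm}

\begin{proof}
We begin with the group $G$ of the previous sections. The orbit map
$G\to(\XX,\dd)$, $g\mapsto g\ell$, is uniformly expansive. Its target has FDC by
Theorem~\ref{th:asdim} and (D1). The preimage of a set of diameter at most $r$ lies
in a left translate of the set $Q$ from Proposition~\ref{pr:balls}. So $G$ has FDC
by (D2).

By Lemma~\ref{lem:fields} and (D4), the general case reduces to that of a countable
group $\Gamma\subset\Bir(S)$, where $S$ is a smooth projective surface over an
algebraically closed field. We use the classification of surfaces
\cite{Badescu01}.

If $S$ is rational, then $\Gamma$ is a subgroup of the Cremona group over a
countable algebraically closed subfield, and we are done.

If $S$ is birationally ruled over a curve of positive genus, then $\Gamma$
preserves the ruling. So it is an extension of two groups covered by
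Lemma~\ref{lem:fields}.

Otherwise $\Gamma$ acts by automorphisms on the unique minimal model of $S$. Its
action on numerical classes of divisors is linear over $\Z$. The kernel of this
action is contained in an algebraic group \cite{Brion18}, which by Chevalley's
theorem is virtually an extension of an abelian group by a linear one. We conclude
by (D4).
\end{proof}

Property (D5) and the results of \cite{HR00}, \cite{Ozawa00}, \cite{Yu00},
\cite{Higson00} now give

\begin{cor}\label{cor:exact}
A group as in Theorem~\ref{th:main} is boundary amenable, has an exact reduced
$C^*$-algebra, and embeds coarsely in a Hilbert space. Its Baum--Connes assembly
map is split injective for all separable coefficient algebras. In particular, it
satisfies the Novikov conjecture.
\end{cor}

\begin{rem}
Finite decomposition complexity also has consequences which are not known to follow
from exactness. If a group as in Theorem~\ref{th:main} has a finite classifying
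space, then its assembly map in algebraic $K$-theory is split injective over every
ring \cite{RTY14}. A closed aspherical manifold with such a fundamental group is
stably topologically rigid \cite{GTY12}.
\end{rem}

\begin{cor}
Let $X$ be a smooth complex projective threefold which is not rationally connected.
Then $\Bir(X)$ has FDC.
\end{cor}

\begin{proof}
If $X$ is uniruled, then the base $Y$ of its maximal rationally connected fibration
\cite{Kollar96} has dimension $1$ or $2$. The subfield $\mathbb C(Y)\subset\mathbb
C(X)$ is $\Bir(X)$-invariant. We apply Theorem~\ref{th:main} to the extensions
$\mathbb C(Y)/\mathbb C$ and $\mathbb C(X)/\mathbb C(Y)$, and use (D4).

If $X$ is not uniruled, then it has a $\mathbb Q$-factorial terminal minimal model,
on which $\Bir(X)$ acts by isomorphisms in codimension one \cite{KM98}. This gives a
linear action on numerical classes of divisors. Its kernel preserves an ample class,
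so it consists of automorphisms and lies in an algebraic group. We conclude as for
minimal surfaces.
\end{proof}

\subsection{Group actions}

We return to a countable algebraically closed field $k$, and let $\Gamma$ be any
subgroup of $G$. An action of $\Gamma$ on a standard probability space $(X,\mu)$
with a quasi-invariant measure is amenable if and only if there are measurable maps
$\theta_n:X\to\Prob(\Gamma)$ with $\|g\theta_n(x)-\theta_n(gx)\|\to0$ for all $g$
and almost all $x$ \cite{AR00}. The next lemma is standard, cf.\
\cite[Proposition~11]{Ozawa06}.

\begin{lem}\label{lem:lift}
Let $\TT$ be a countable $\Gamma$-set with amenable stabilizers. If there are
measurable maps $\mu_n:X\to\Prob(\TT)$ with $\|g\mu_n(x)-\mu_n(gx)\|\to0$ for all
$g$ and almost all $x$, then the action on $X$ is amenable.
\end{lem}

\begin{proof}
By translating almost invariant measures on stabilizers, we find
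$\nu_t\in\Prob(\Gamma)$, $t\in\TT$, such that $\|g\nu_t-\nu_{gt}\|$ is as small as we
wish for any prescribed finite set of pairs $(g,t)$. For fixed $n$, most of the mass
of $\int\mu_n\,d\mu$ lies on a finite set. So the maps
$x\mapsto\sum_t\mu_n(x)(t)\,\nu_t$, with suitable $\nu_t$ depending on $n$, are
approximately equivariant in the mean. A subsequence is approximately equivariant
almost everywhere.
\end{proof}

Let $\Lambda'$ be obtained from $\Lambda$ by removing the cusps which belong to
$\YY_1$.

\begin{thm}\label{th:boundary}
The action of $\Gamma$ on $\Lambda'$ is amenable with respect to every
quasi-invariant measure. The same is true of its action on the space of two-point
subsets of $\Lambda'$.
\end{thm}

\begin{proof}
Let $\TT$ be the disjoint union of $\YY_9$ and of the set of linearly independent
triples of elements of $\YY$. By Proposition~\ref{pr:solvable} all its stabilizers
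are amenable.

A line in $\ZZ\otimes\mathbb R$ contains at most one element of each $\YY_i$. A plane
spanned by two elements of $\YY$ is non-degenerate, and contains at most two elements
of each $\YY_i$. For $i\le8$ this is because the equations prescribing $y^2$ and
$\kappa(y)\ne0$ have at most two solutions in such a plane. For $i=9$ it is because
the plane has only two isotropic lines.

Let $\xi\in\Lambda_0$. By the second inequality of Theorem~\ref{th:lambda}, the
measure $\lambda_T(\ell,\xi)^{\otimes3}$ gives mass at most $30C/T$ to linearly
dependent triples. For $T>60C$ let $\mu_T(\xi)$ be its normalized restriction to
independent triples. Since $g\lambda_T(\ell,\xi)=\lambda_T(g\ell,g\xi)$, the first
inequality of Theorem~\ref{th:lambda} gives
$$
\sup_{\xi\in\Lambda_0}\|g\mu_T(\xi)-\mu_T(g\xi)\|\longrightarrow0\qquad\text{as }
T\to\infty\;.
$$
For a cusp $y\in\YY_9$ let $\mu_T(y)$ be the point mass at $y$. For a two-point set,
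take the average of the two measures. Now apply Lemma~\ref{lem:lift}.
\end{proof}

The space $\Omega=\ov\XX\sqcup\Lambda$ can be identified with the set of classes of
degree $1$ in the closure of $\CC$. This is a closed bounded convex subset of a
separable Hilbert space, so it is compact and metrizable in the weak topology. The
action $z\mapsto gz/(gz\cdot\ell)$ is weakly continuous.

\begin{thm}\label{th:elementary}
An ergodic action of $\Gamma$ on $(X,\mu)$ is amenable if and only if at least one of
the following holds.
\begin{itemize}
\item[(i)] There is a measurable equivariant map from $X$ to the space of subsets of
$\Lambda'$ with one or two points.
\item[(ii)] The action is induced from an amenable action of the stabilizer in
$\Gamma$ of a non-empty finite subset of $\YY$.
\end{itemize}
\end{thm}

\begin{proof}
In case (i) we compose the given map with the maps $\mu_T$ and apply
Lemma~\ref{lem:lift}. An induced action is amenable if and only if the inducing action
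is \cite{Zimmer78}, which settles case (ii).

Conversely, an amenable action admits a measurable equivariant map $x\mapsto\nu_x$ to
$\Prob(\Omega)$ \cite{Zimmer84}. By ergodicity, one of the following three cases holds
for almost all $x$.

If $\nu_x$ charges $\ov\XX$, we integrate $\Phi$ against the normalized restriction of
$\nu_x$. This gives an equivariant map to $\Prob(\YY)$. Taking the atoms of maximal
weight, we get an equivariant map to the countable set of finite subsets of $\YY$. Its
essential range is a single orbit, which gives (ii).

Suppose next that $\nu_x$ is concentrated on $\Lambda$, but not on two points. Then
$\nu_x^{\otimes3}$ charges the set of triples of distinct points. Such a triple has
unique representatives $\xi_1,\xi_2,\xi_3$ with pairwise products equal to $1$, and so
determines the point $(\xi_1+\xi_2+\xi_3)/\sqrt6$ of $\ov\XX$. This brings us back to
the previous case.

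Finally, suppose that $\nu_x$ is concentrated on at most two points of $\Lambda$. If
some of its atoms are cusps from $\YY_1$, we keep only those and obtain (ii). Otherwise
(i) holds.
\end{proof}

\begin{rem}
For a word hyperbolic group, the corresponding description of amenable actions in terms
of the boundary and its symmetric square is due to Kaimanovich \cite{Kaimanovich04}. In
our setting the stabilizers of classes may be non-amenable, and (ii) accounts for them.
\end{rem}

\begin{rem}
The space $\Omega$ also gives a shorter proof of boundary amenability of $G$, though not
of FDC. Map $\Omega$ to $\Prob(\YY)$ by $\Phi$ on $\ov\XX$, by $\lambda_T(\ell,\cdot)$
on $\Lambda_0$, and by point masses on the cusps. These maps are Borel and uniformly
approximately equivariant, and the stabilizers in $\YY$ are exact by
Proposition~\ref{pr:stab}. So Ozawa's criterion \cite[Proposition~11]{Ozawa06} applies.
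\end{rem}

\subsection{Limits of the results}

\begin{ex}
\emph{Finite decomposition complexity cannot be replaced with finite asymptotic
dimension.} If $s\in k^*$ has infinite order, then the transformations
$$
(x,y)\mapsto(sx,y)\qquad\text{and}\qquad(x,y)\mapsto(x,(x-1)y)
$$
generate the wreath product $\Z\wr\Z$. This group contains $\Z^n$ for every $n$.
\end{ex}

\begin{ex}
\emph{The cusps from $\YY_1$ have to be removed in Theorem~\ref{th:boundary}.} The class
of a pencil of lines is fixed by a subgroup $\PGL_2(k(t))$ of the de Jonqui\`eres group.
It defines a point of $\Lambda$, since it is a boundary limit of the orbit of $\ell$
under this subgroup. The subgroup is not amenable, so the action of $G$ on the orbit of
this point is not amenable either.
\end{ex}

Nor can the lattice be dispensed with. Osajda \cite{Osajda20} constructed non-exact
groups acting properly on CAT($0$) cube complexes, and such groups also act properly on
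the infinite-dimensional real hyperbolic space.

We do not know whether $\Bir(\PP^n)$ is boundary amenable for $n\ge3$. Our argument uses
the Lorentzian intersection form of a surface, both for the gap and for the convergence
of geodesics, and this form has no direct counterpart in higher dimension.

\end{document}
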